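\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{theoremn}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\arXiv}[1]{\href{http://arxiv.org/abs/#1}{arXiv:#1}}
\def\bibaut#1{{\sc #1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Per}{Per}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
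\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\LG}{\mathrm{LG}}

\begin{document}

\title[Abelian fivefolds in characteristic two]{The moduli space of abelian fivefolds is rational in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the moduli space of principally polarized abelian varieties of dimension five is rational over every field of characteristic two. To this end we show that it is birational to the quotient, by the Weyl group of $E_6$, of a $\P^5$-bundle over the spinor tenfold. The proof uses conic bundles over the quintic del Pezzo surface, a totally degenerate Prym curve, and Springer's theorem on quadratic forms.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
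The basic question in the birational geometry of the moduli space $\A_g$ of principally polarized abelian varieties is whether its general member can be described by free parameters, and whether this can be done so that each isomorphism class occurs only once. Over the complex numbers the first half of the question is settled. By work of Tai \cite{Tai}, Freitag \cite{Fr} and Mumford \cite{Mum}, $\A_g$ is of general type for $g\geq 7$. Dittmann, Salvati Manni and Scheithauer \cite{DSS} showed that $\A_6$ has non-negative Kodaira dimension, and a recent preprint of Wang \cite{Wa} proves that this dimension is zero. For $g\leq 5$ the space $\A_g$ is unirational. This is due to Clemens \cite{Cle} for $g=4$, and to Donagi \cite{Do84}, Mori and Mukai \cite{MM} and Verra \cite{Ver84} for $g=5$; see Loughran and Sankaran \cite{LS} for unirationality over $\Q$.

Much less is known about the second half, that is, about rationality. Igusa \cite{Ig} proved that $\A_2$ is rational, and Katsylo \cite{Kat} did the same for $\A_3$ over $\C$. The distinction matters for moduli of abelian varieties: Bolognesi and Massarenti \cite{BM} found that, among the moduli spaces of abelian surfaces with a symmetric theta structure and an odd theta characteristic, some are rational while others are unirational and irrational. As far as we know, the last unirational member of the series, $\A_5$, has not been shown to be rational over any field. Our main result is the following.

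\begin{theoremn}\label{main}
Let $k$ be any field of characteristic two. The coarse moduli space $\A_{5,k}$ of principally polarized abelian fivefolds is rational over $k$.
\end{theoremn}

It is enough to treat $k=\F_2$. As in \cite{BM}, we look for a finite cover of the moduli space which has a simple projective model. Let $W$ be the Weyl group of $E_6$ and let $\fh=E_6/2E_6$ be its six-dimensional representation over $\F_2$. Let $\Sigma$ be the spinor tenfold over $\F_2$, which parametrizes one of the two families of maximal totally singular subspaces for a split quadratic form in ten variables. Theorem \ref{main} follows from the next statement, which collects Theorems \ref{model} and \ref{quotient} and Lemma \ref{orthogonal}.

\begin{theoremn}\label{structure}
There are a faithful action of $W$ on $\Sigma$ and a $W$-linearized vector bundle $\cN$ of rank six on $\Sigma$ such that, over $\F_2$,
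\begin{itemize}
\item[-] $\A_{5,\F_2}$ is birational to $\P(\cN)/W$;
\item[-] $\P(\cN)/W$ is birational to $\fh/W\times\mathbb{A}^9$, and $\fh/W$ is rational.
\end{itemize}
\end{theoremn}

We start from a family of conic bundles over the quintic del Pezzo surface, which was used by Farkas and Verra \cite{FV} to parametrize Prym curves of genus six. Cheltsov, Kuznetsov and Shramov \cite{CKS} related it to the Coble fourfold, and hence to the symmetric group $S_6$. We write the family over $\Z$, with the space of quadratic forms $Q$ in five variables as its base. In characteristic zero a quadratic form is determined by the graph of its polar form, so this base is an open subset of the Lagrangian Grassmannian $\LG(5,10)$. There $S_6$ and one further involution generate a linear action of $W$, whose quotient is birational to $\A_5$. This description is only a step for us; we prove it in full because we need the action on an explicit lattice.

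In characteristic two the polar form is alternating, and it does not change when the square of a linear form is added to $Q$. The parameter space therefore acquires a fibration over $\Sigma$ with five-dimensional linear fibers. We prove that $W$ preserves this fibration and that the quotient is still $\A_5$. Five linear parameters are just enough to replace the fibers by $\P(\fh)$, and rationality follows by projecting to $\P(\fh)/W$. The fibration is special to characteristic two, and we do not decide whether $\A_5$ is rational over $\C$.

Several of the techniques come from earlier work. Comparing the Prym varieties of two conic bundle structures on one threefold is an idea of Verra \cite{Ver04}, and the Lagrangian description of symmetric degeneracy loci is in the spirit of Eisenbud, Popescu and Walter \cite{EPW}. Dominance of a period map is deduced from a totally degenerate curve in \cite{ADFIO}. The last step is a twisting argument as in \cite{DR}; Scavia \cite{Sc} recently applied a similar argument, with a quadric in place of $\Sigma$, to Noether's problem.

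\subsection*{Plan of the paper}
Section \ref{prelim} lists the known results that we use. In Section \ref{family} we construct the family of conic bundles over $\Z$. In Section \ref{degenerate} we analyze one member of it in characteristic two, and deduce that the family dominates $\A_5$ both in characteristic two and in characteristic zero. The action of $W$ is constructed in Section \ref{weyl}. In Section \ref{birational} we reduce it modulo two and prove Theorems \ref{main} and \ref{structure}.

\section{Notation and Preliminaries}\label{prelim}
Projective bundles parametrize lines. The polar form of a quadratic form $q$ is
$$B_q(m,m')=q(m+m')-q(m)-q(m').$$
If $M$ is a lattice, $\Sym^2M^*$ is the lattice of integral quadratic forms on $M$, and $\overline{M}=M/2M$.

\subsubsection{Moduli spaces}
We write $\A_5$ for the coarse moduli scheme over $\Z$. It is normal, integral and flat over $\Z$, with geometrically irreducible fibers of dimension $15$ \cite[Chapter IV]{FC}. For a field $k$, we write $\A_{5,k}$ for the coarse space of the moduli problem over $k$. Its formation commutes with field extensions, and the natural map $\A_{5,k}\to\A_5\otimes k$ is a universal homeomorphism.

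Let $\cR_6$ be the complex moduli space of connected \'etale double covers of smooth curves of genus six. It is irreducible of dimension $15$.

\begin{Theorem}[{\cite{DS}, \cite[Theorem 4.2]{Do92}}]\label{donagi}
The Prym map $\cR_6\to\A_{5,\C}$ is dominant of degree $27$. Its monodromy group is $W$, acting as on the lines of a smooth cubic surface.
\end{Theorem}

This action is primitive, since the stabilizer of a line has orbits of sizes $1$, $10$ and $16$. The group $W$ has order $51840$, and its only non-trivial proper normal subgroup has index two. It acts on $\fh$ as the full orthogonal group of a quadratic form with non-degenerate polar form.

We also recall that a general complex curve of genus six embeds in the quintic del Pezzo surface $S$ as a member of $|-2K_S|$, and that the embedding is unique up to $\Aut(S)=S_5$ \cite{SB}. The group $S_5$ permutes the five conic fibrations of $S$ in the standard way.

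\subsubsection{Conic bundles}\label{conics}
Let $\Pi$ be a vector bundle of rank three on a scheme $S$, with a quadratic form $q:\Pi\to\OO_S$. The half-discriminant of $q$ is a section of $(\det\Pi)^{-2}$. Its zero scheme $C$, the \textit{discriminant}, is the locus over which the conic $q=0$ is singular.

Suppose that $B_q$ has rank at least two everywhere. Equivalently, each geometric conic is smooth or a pair of distinct lines; we will say that the conics are \textit{reduced}. Locally there is then an orthogonal decomposition $\Pi=\Pi'\oplus\OO_S\,n$ with $B_q$ perfect on $\Pi'$, and $C$ is defined by $q(n)=0$. Over $C$ the vector $n$ generates the radical $\cK$ of $B_q$, and it gives the vertex of the conic. The isotropic lines of $\Pi|_C/\cK$ form an \'etale double cover $\widetilde{C}\to C$, which parametrizes the components of the singular conics. These constructions commute with base change and do not require $2$ to be invertible.

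\begin{Theorem}[\cite{Be,Bel,CG}]\label{jacobian}
Let $S$ be a smooth projective complex rational surface. Assume that the conics are reduced, that $C$ is a smooth curve and that $\widetilde{C}$ is connected. Then $T=\{q=0\}\subset\P(\Pi)$ is a smooth threefold, and its principally polarized intermediate Jacobian is the Prym variety of $\widetilde{C}\to C$. If two such threefolds are birational, and their Prym varieties are indecomposable and are not Jacobians, then these Prym varieties are isomorphic.
\end{Theorem}

\subsubsection{Quotients and quadratic forms}
Let a finite group $G$ act faithfully on an integral variety $Z$, and let $\cN$ be a $G$-linearized vector bundle of rank $r$ on $Z$. By Galois descent the generic fiber of $\cN$ has an invariant basis. Writing $\sim$ for birational equivalence over the ground field, we get the \textit{no-name lemma}:
\begin{equation}\label{noname}
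\cN/G\sim Z/G\times\mathbb{A}^r,\qquad \P(\cN)/G\sim Z/G\times\P^{r-1}.
\end{equation}
We will also use Springer's theorem, which holds in every characteristic \cite[Corollary 18.5]{EKM}: an anisotropic quadratic form remains anisotropic over any field extension of odd degree.

\subsubsection{Totally degenerate abelian varieties}\label{periods}
Let $\Omega$ be an algebraically closed field, complete for a non-trivial real valuation $\nu$ which is trivial on an algebraically closed subfield $k$. An abelian variety $A$ over $\Omega$ is \textit{totally degenerate} if its semistable reduction is a torus. It is then the analytic quotient of a torus by a lattice, and this presentation is functorial in $A$ \cite{BL}. We denote by $\Per(A)\subset\mathbb{R}$ the $\Q$-span of the numbers $\nu(\chi(\gamma))$, where $\chi$ runs over the characters of the torus and $\gamma$ over the lattice. It is an isogeny invariant.

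\begin{Lemma}\label{abhyankar}
If a totally degenerate abelian variety $A$ is defined over an algebraically closed field $K_0$, with $k\subset K_0\subset\Omega$, then $\dim_{\Q}\Per(A)\leq\mathrm{trdeg}(K_0/k)$.
\end{Lemma}
\begin{proof}
The semistable reduction of $A$, and hence its uniformization, is defined over the closure of $K_0$ in $\Omega$. So $\Per(A)\subset\nu(K_0^*)$. Elements of $K_0$ with $\Q$-linearly independent valuations are algebraically independent over $k$.
\end{proof}

Suppose that a smooth curve over $\Omega$ has a semistable model whose special fiber has rational components, with dual graph $\mathcal{G}$ and with local equation $uv=t_e$ at the node $e$. Then its Jacobian is totally degenerate. Both the character group and the lattice are naturally $H_1(\mathcal{G},\Z)$, and by \cite{BR}
\begin{equation}\label{pairing}
\nu(\gamma'(\gamma))=\sum_e\nu(t_e)\,\gamma_e\gamma'_e,
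\end{equation}
where $\gamma_e$ is the coefficient of the oriented edge $e$ in the cycle $\gamma$.

\section{Six points in the plane and conic bundles over the quintic del Pezzo surface}\label{family}
The complex geometry behind this section can be found in \cite[Section 2]{FV} and \cite{CKS}. We need it over $\Z$, and so we work with explicit formulas.

\subsection{Invariants of six points}
Let $p_1,\dots,p_6$ be vectors in three-space, and let $[ijk]=\det(p_i,p_j,p_k)$. An $SL_3$-invariant which is homogeneous in each vector is determined by its values at
$$p_1=(1,0,0),\quad p_2=(0,1,0),\quad p_3=(0,0,1),\quad p_4=(1,1,1),\quad p_5=x,\quad p_6=y.$$
For each cyclic permutation $(i,j,k)$ of $(1,2,3)$ we set
$$
\begin{array}{ll}
a_i=x_i(y_j-y_k)=\pm[jk5][i46], & a_i'=y_i(x_j-x_k)=\pm[jk6][i45],\\[2pt]
X_i=x_i(x_j-x_k)=\pm[jk5][i45], & Y_i=y_i(y_j-y_k)=\pm[jk6][i46],
\end{array}
$$
and $s_i=a_i+a_i'$. Thus $s_i=B_{Y_i}(x,y)$, and
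\begin{equation}\label{relations}
\sum X_i=\sum Y_i=\sum s_i=0,\qquad X_iY_i=a_ia_i'.
\end{equation}
Let $M\subset\Z^6$ be the lattice of vectors with sum zero. We regard $a_i$ and $a_i'$ as the coordinate functions on $M$, and put
$$b(x,y)=(a_1,a_1',a_2,a_2',a_3,a_3'),\qquad z=X_1Y_2=\pm[145][235][136][246].$$

By a theorem of Coble \cite[Chapter I]{DO}, the ten products $[ijk][lmn]$ of complementary brackets generate a polynomial ring in five variables over $\Q$. The invariants of equal degree in the six vectors form a free module over this ring. A basis consists of $1$ and $X_1Y_2-X_2Y_1$, the condition for the six points to lie on a conic.

\begin{Lemma}\label{lattice}
The $\Z$-span of the ten products of complementary brackets is $M^*$. The sum $\Sym^2M^*+\Z z$ is direct, and it is stable under $S_6$.
\end{Lemma}
\begin{proof}
Six of the products are, up to sign, the $a_i$ and $a_i'$, and $S_4$ permutes them up to sign. The other four form the $S_4$-orbit of $[123][456]=a_1+a_2+a_3$. Since the span has rank five, the first claim follows.

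By (\ref{relations}), modulo $\Sym^2M^*$ we have $X_iY_j\equiv\pm z$ for all $i\neq j$, and $X_1Y_2-X_2Y_1\equiv 2z$. So the sum is direct, and it is stable under $S_4$ and under the transposition $(56)$. The permutation $(15)(26)$ fixes $z$ up to sign. These permutations generate $S_6$.
\end{proof}

Let $\cQ\cong\mathbb{A}^{15}_{\Z}$ be the affine space of quadratic forms on $M$. For $\sigma\in S_6$ we write
$$\sigma z=\mu_\sigma z+P_\sigma,\qquad \mu_\sigma=\pm1,\quad P_\sigma\in\Sym^2M^*.$$
We let $S_6$ act on $\cQ$ by
\begin{equation}\label{star}
\sigma*Q=\mu_\sigma(\sigma Q-P_\sigma),\quad\text{so that}\quad z-\sigma*Q=\mu_\sigma\,\sigma(z-Q).
\end{equation}

\subsection{The conic bundles}
From now on $S$ is the blow-up of $\P^2_{\Z}$ along the four disjoint sections $p_1,\dots,p_4$. We denote by $E=\sum E_p$ the exceptional divisor and by $H$ the class of a line. The \textit{ten lines} of $S$ are the four curves $E_p$ and the strict transforms of the six lines joining two of the four points.

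\begin{Lemma}\label{bundle}
The images of the linear maps $y\mapsto b(x,y)$, for $x\in S\setminus E$, extend to a subbundle $\Pi\subset M\otimes\OO_S$ of rank three with $\det\Pi=\OO_S(K_S)$. The function $z$ extends to a quadratic form on $\Pi$.
\end{Lemma}
\begin{proof}
Each coordinate of $b(x,y)$ is the equation of one of the six lines evaluated at $x$, times the equation of the opposite line evaluated at $y$. A point $x$ other than the four given ones lies on at most two of these lines. If $b(x,y)=0$, then $y$ satisfies the equations of four of them, and so $y=0$. Hence $b$ embeds $\OO_S(-H)^{\oplus3}$ as a subbundle away from $E$.

Near a point of $E_p$, let $\varepsilon$ be a local equation of $E$. The $X_i$ generate the ideal of $p$, so $X_i=\varepsilon\overline{X}_i$ with $\overline{X}=(\overline{X}_1,\overline{X}_2,\overline{X}_3)$ nowhere zero. Define $\Pi$ by adjoining the rational section $y=x/\varepsilon$ to $\OO_S(-H)^{\oplus3}$. Then $\det\Pi=\OO_S(-3H+E)$. Write $y=(t/\varepsilon)x+y'$, with $y'$ in a fixed complement of $p$. In the fiber coordinates $(t,y')$ of $\Pi$ we have
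\begin{equation}\label{local}
\begin{array}{c}
a_i=t\overline{X}_i+x_i(y_j'-y_k'),\qquad a_i'=t\overline{X}_i+y_i'(x_j-x_k),\\[3pt]
z=\overline{X}_1\left(t^2\overline{X}_2+t\,s_2(x,y')+\varepsilon Y_2(y')\right).
\end{array}
\end{equation}
These expressions are regular. By $S_4$-symmetry it is enough to check injectivity on the fibers over $x=p_4$. There the equations $a_i'=0$ give $t=0$, and then the equations $a_i=0$ give $y'=0$.
\end{proof}

\begin{Definition}
For a point $Q$ of $\cQ$, we denote by $T_Q\subset\P(\Pi)$ the conic bundle defined by the quadratic form $z-Q|_\Pi$, and by $C_Q$ its discriminant. If the conics are reduced, $\widetilde{C}_Q\to C_Q$ is the associated double cover.
\end{Definition}

When $C_Q$ is a curve, it belongs to $|-2K_S|$ and has arithmetic genus six.

\begin{Remark}\label{permutations}
Over $\C$, the complement of the ten lines in $S$ is the moduli space of five ordered points in linear general position in $\P^2$. The moduli space of six such points is an open subset of $\P(\Pi)$. By (\ref{star}), every $\sigma\in S_6$ induces a birational map $T_Q\dashrightarrow T_{\sigma*Q}$, provided that both threefolds are irreducible with smooth generic conic. If $\sigma\in S_5$, this map lies over the automorphism $\sigma$ of $S$, and on fibers it is induced by the linear map $\sigma:\Pi_x\to\Pi_{\sigma x}$.
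\end{Remark}

\section{A totally degenerate Prym curve in characteristic two}\label{degenerate}
In this section $k=\overline{\F}_2$. For a triple $u$ with sum zero we put $h(u)=u_1^2+u_1u_2+u_2^2$; this is a symmetric function of $u_1,u_2,u_3$. We study the point
$$Q_0=a_1a_1'+a_2a_2'+h(s)\in\cQ(\F_2).$$
It is the analogue of one of the highly symmetric conic bundles of \cite{CKS}, whose discriminants lie in the Wiman--Edge pencil. Write $C_0=C_{Q_0}$. The equation of $T_{Q_0}$ is
$$F=z+Q_0=X_1Y_1+X_3Y_2+h(s).$$
By (\ref{relations}), $F$ is invariant under the cyclic permutation of the indices $1,2,3$.

\subsection{The discriminant and its deformations}
\begin{Proposition}\label{versal}
The conics of $T_{Q_0}$ are reduced, and $C_0$ is the union of the ten lines of $S_k$. Let $uv=t_e$ be a formal local equation of the family of discriminants at the node $e$ of $C_0$. Then the fifteen functions $t_e$ are formal coordinates on $\cQ_k$ at $Q_0$.
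\end{Proposition}
\begin{proof}
Let $S^\circ\subset S_k$ be the inverse image of the affine plane $x_1+x_2+x_3=1$. The four blown-up points are the $\F_2$-points of this plane, and on it $X_i=x_i^2+x_i$. We use the coordinates of (\ref{local}) at every point of $S^\circ$, taking $\varepsilon$ to be a unit away from $E$ and $y'$ in the plane $\sum y_i'=0$. Then $s_i=y_i'$, so $(t,s_1,s_2)$ are fiber coordinates, and
\begin{equation}\label{chart}
a_i=t\overline{X}_i+x_is_i,\qquad a_i'=t\overline{X}_i+(1+x_i)s_i,\qquad \varepsilon Y_i=t^2\overline{X}_i+ts_i+\varepsilon s_i^2.
\end{equation}
Therefore
\begin{equation}\label{F}
F=h(\overline{X})\,t^2+(\overline{X}_1s_1+\overline{X}_3s_2)\,t+X_1s_1^2+X_3s_2^2+h(s).
\end{equation}
The coefficient of $s_1s_2$ is $1$, so the conics over $S^\circ$ are reduced. The radical of $B_F$ is generated by the vector $n$ with
\begin{equation}\label{vertex}
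t=1,\qquad (s_1,s_2,s_3)=(\overline{X}_3,\overline{X}_1,\overline{X}_2).
\end{equation}
Substituting, we find $F(n)=\varepsilon\overline{X}_1\overline{X}_2\overline{X}_3$. Hence $C_0$ is a curve containing the ten lines. Their sum already has class $-2K_S$, so it equals $C_0$.

The curve $C_0$ has twelve nodes on $E$. Its only points outside $S^\circ$ are the other three nodes, namely $(0,1,1)$ and its cyclic permutations. At $x=(0,1,1)$ we have $s_1=0$, $s_2=y_1+y_2+y_3$ and
$$F=y_2^2+y_2s_2+s_2^2.$$
This conic is reduced, with vertex $y=(1,0,1)$. The first assertion is proved.

Let $n_e\in\overline{M}$ be the vertex of the conic over the node $e$. The differential $dt_e$ at $Q_0$ is a non-zero multiple of the derivative with respect to $Q$ of a local equation of the discriminant, evaluated at $e$. By Section \ref{conics}, and since $n_e$ lies in the radical of $B_F$, it is a non-zero multiple of the linear function $\dot{Q}\mapsto\dot{Q}(n_e)$. We have to show that these fifteen functions are independent.

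Write the vectors of $\overline{M}\subset\F_2^6$ as three pairs. The vertex over $(0,1,1)$ is $(00,00,11)$. By (\ref{chart}) and (\ref{vertex}), the vertex over the node of $E$ with coordinates $x\in\F_2^3$ and $\overline{X}=(0,1,1)$ has pairs
$$(x_1,1+x_1),\qquad (1,1),\qquad (1+x_3,x_3),$$
and $(x_1,x_3)$ takes all four values. By cyclic symmetry, the $n_e$ are the fifteen vectors in which one pair is $11$ and the other two are either both $00$ or both in $\{01,10\}$. These are exactly the vectors $r_i$ and $r_i+r_j$, for $i<j$, where
$$
\begin{array}{c}
r_1=(11,00,00),\quad r_2=(10,11,10),\quad r_3=(10,11,01),\\[2pt]
r_4=(01,10,11),\quad r_5=(01,01,11)
\end{array}
$$
is a basis of $\overline{M}$. A quadratic form vanishing on all of them is zero.
\end{proof}

\subsection{The double cover}
Let $\mathcal{G}$ be the dual graph of $\widetilde{C}_0$, and let $H^-\subset H_1(\mathcal{G},\Q)$ be the anti-invariant part for the covering involution. Each node $e$ of $C_0$ defines, up to sign, a linear form $l_e$ on $H^-$: the coefficient of one of the two edges over $e$.

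\begin{Lemma}\label{cycles}
The curve $\widetilde{C}_0$ is connected, $\dim H^-=5$, and the fifteen quadratic forms $l_e^2$ on $H^-$ are linearly independent.
\end{Lemma}
\begin{proof}
By (\ref{vertex}), the vertex of a singular conic over $S^\circ$ is not on the line $t=0$. So the two components of the conic correspond to its two points on this line. Fix $\zeta\in\F_4\setminus\F_2$. Over $E_p$, equation (\ref{F}) shows that these points are $s_1=\zeta s_2$ and $s_1=(\zeta+1)s_2$. Call the corresponding sheets $E_p^+$ and $E_p^-$. This labelling is invariant under the cyclic symmetry, because $s_1=\zeta s_2$ implies $s_2=\zeta s_3$.

Over either of the lines $x_1=0$ and $x_1=1$ we have
$$F|_{t=0}=s_1^2+s_1s_2+(1+x_2+x_2^2)s_2^2=\big(s_1+(\zeta+x_2)s_2\big)\big(s_1+(\zeta+1+x_2)s_2\big).$$
Such a line meets $E$ at $x_2=0$ and $x_2=1$. By cyclic symmetry we conclude that, for any two distinct blown-up points $p$ and $p'$, one sheet over the line through them joins $E_p^+$ to $E_{p'}^-$, and the other joins $E_p^-$ to $E_{p'}^+$. Going around a triangle exchanges the sheets, so $\widetilde{C}_0$ is connected.

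Put $v_1=(0,1,1)$, $v_2=(1,0,1)$ and $v_3=(1,1,0)$. Let $D_i(p)$ be the sheet over the line through $p$ and $p+v_i$ which meets $E_p^+$. Given an anti-invariant chain, let $f_i(p)$ be the coefficient of the edge from $E_p^+$ to $D_i(p)$. For the chain to be a cycle we need, first of all, $f_1+f_2+f_3=0$. Next, the edge leaving $D_i(p)$ over the node outside $S^\circ$ must have coefficient
$$g_i(p)=f_i(p)-f_i(p+v_i).$$
This edge ends on a sheet over the parallel line, which is $D_i(p+v_m)$ for some $m\neq i$ depending only on $i$. The remaining condition is thus $g_i(p+v_m)=-g_i(p)$.

The functions $1$ and $\chi_i=(-1)^{x_i}$, for $i=1,2,3$, are a basis of the functions on the four points. Translation by $v_i$ fixes $\chi_i$ and changes the sign of the other two. So the last condition says that $g_i$ is a multiple of $\chi_{j(i)}$, where $j(i)$ is the index different from $i$ and $m$. Equivalently,
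$$f_i=c_i+\alpha_i\chi_i+\beta_i\chi_{j(i)}.$$
By cyclic symmetry $i\mapsto j(i)$ is a $3$-cycle. The condition $\sum f_i=0$ becomes $\sum c_i=0$ and $\beta_i=-\alpha_{j(i)}$. Hence $H^-$ has dimension five, with coordinates $c_1,c_2,\alpha_1,\alpha_2,\alpha_3$, and up to sign the forms $l_e$ are
$$c_i\pm\alpha_i\pm\alpha_{j(i)},\qquad 2\alpha_i\qquad(i=1,2,3).$$
The span of their squares contains $\alpha_i^2$, $\alpha_i\alpha_{j(i)}$, $c_i^2$, $c_i\alpha_i$ and $c_i\alpha_{j(i)}$ for all $i$. Any two of the $c_i$ are independent, so these span the $15$-dimensional space of quadratic forms on $H^-$.
\end{proof}

\subsection{The period map}
Let $R$ be the local ring of $\cQ$ at the generic point of $\cQ_{\F_2}$. It is a discrete valuation ring with fraction field $\Q(\cQ)$ and residue field $\kappa=\F_2(\cQ)$.

\begin{Theorem}\label{dominant}
Over $R$, the conics are reduced and $\widetilde{C}_Q\to C_Q$ is an \'etale double cover of smooth curves with geometrically connected fibers. The Prym variety of the generic fiber extends to a principally polarized abelian scheme $P$ over $R$. The classifying morphism $\Spec R\to\A_5$ maps the closed point to the generic point of $\A_5\otimes\F_2$, and the generic point to the generic point of $\A_5$.
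\end{Theorem}
\begin{proof}
By Proposition \ref{versal} and Lemma \ref{cycles}, over a neighborhood of $Q_0$ in $\cQ$ the conics are reduced, and $\widetilde{C}_Q$ and $C_Q$ are flat families of geometrically connected nodal curves. Since no $t_e$ is zero, they are smooth over $R$.

Let $J$ be the Jacobian of $\widetilde{C}_Q$ over $R$, and let $\iota$ be the covering involution. The generic Prym variety is an abelian subvariety of the generic fiber of $J$. It therefore has good reduction, and its principal polarization extends. The homomorphisms between $P$ and $J$, whose compositions are $1-\iota$ and $2$, extend as well. So $P_\kappa$ is isogenous to the image of $1-\iota$ on $J_\kappa$.

Choose positive real numbers $w_e$, linearly independent over $\Q$. By Proposition \ref{versal}, the completed local ring of $\cQ_k$ at $Q_0$ is the power series ring in the $t_e$. Give it the monomial valuation $\nu$ with $\nu(t_e)=w_e$, and let $\Omega\supset\kappa$ be a complete algebraically closed extension of its fraction field. The components of $\widetilde{C}_0$ are rational, so $J_\Omega$ and $P_\Omega$ are totally degenerate. Restricting (\ref{pairing}) to the anti-invariant part, we see that $\Per(P_\Omega)$ is spanned by the numbers
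$$2\sum_e w_e\,l_e(\gamma)l_e(\gamma'),\qquad\gamma,\gamma'\in H^-.$$
By Lemma \ref{cycles} the vectors $(l_e(\gamma)l_e(\gamma'))_e$ span $\Q^{15}$. Hence $\dim_\Q\Per(P_\Omega)=15$.

Now $P_\Omega$ is defined over the algebraic closure of the residue field of its moduli point. By Lemma \ref{abhyankar} this field has transcendence degree $15$, so the moduli point is the generic point of $\A_5\otimes\F_2$. That point has codimension one in $\A_5$. The generic point of $\Spec R$ maps to a proper generization of it, which must be the generic point of $\A_5$.
\end{proof}

In particular, $Q\mapsto(\widetilde{C}_Q\to C_Q)$ defines a dominant rational map $\cQ_\C\dashrightarrow\cR_6$, and we have finite extensions
$$\C(\A_5)\subset\C(\cR_6)\subset\C(\cQ).$$

\section{The Weyl group of \texorpdfstring{$E_6$}{E6} and the Lagrangian Grassmannian}\label{weyl}
\subsection{An integral group of symmetries}
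Consider the lattice $V=M\oplus M^*$ with the unimodular symplectic form
$$\omega\big((m,\xi),(m',\xi')\big)=\xi(m')-\xi'(m),$$
and let $\LG$ be its Lagrangian Grassmannian over $\Z$. To a quadratic form $Q$ we attach the graph
$$L_Q=\{(m,B_Q(m,\cdot))\}.$$
This defines a morphism $\cQ\to\LG$, which is an open immersion over $\Z[1/2]$. For $\sigma\in S_6$ we put
\begin{equation}\label{gsigma}
g_\sigma(m,\xi)=\Big(\sigma m,\ \mu_\sigma\big(\sigma\xi-B_{P_\sigma}(\sigma m,\cdot)\big)\Big).
\end{equation}
This is an action of $S_6$ on $V$. The map $g_\sigma$ multiplies $\omega$ by $\mu_\sigma$, and $g_\sigma L_Q=L_{\sigma*Q}$.

We need one more symmetry. For a triple $X$ with sum zero, set
$$u(X)=\big((X_1,X_1,X_2,X_2,X_3,X_3),\ X_1s_2\big),$$
where $s_2=a_2+a_2'$ is regarded as an element of $M^*$. Then
$$\omega(u(X),u(X'))=2(X_1X_2'-X_1'X_2).$$
Let $U\subset V$ be the sublattice spanned by $u_1=u(1,0,-1)$ and $u_2=u(0,1,-1)$, and define
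\begin{equation}\label{rho}
\rho(v)=v-\omega(v,u_2)\,u_1+\omega(v,u_1)\,u_2.
\end{equation}
Since $\omega(u_1,u_2)=2$, the map $\rho$ is $-1$ on $U$ and $+1$ on $U^\perp$. It is thus a symplectic involution of $V$.

\begin{Definition}
We denote by $\Gamma\subset GL(V)/\{\pm1\}$ the group generated by $\rho$ and the $g_\sigma$ with $\sigma\in S_6$. We denote by $\Gamma_0$ the subgroup generated by $\rho$ and the $g_\sigma$ with $\sigma\in S_5$.
\end{Definition}

The group $\Gamma$ acts on the scheme $\LG$, and it acts faithfully on the function field $\Q(\LG)=\Q(\cQ)$.

\subsection{Prym curves as Lagrangian degeneracy loci}
In this subsection we work over $\C$. The quadratic form $z$ defines a Lagrangian subbundle $\Lambda\subset V\otimes\OO_S$, with fibers
$$\Lambda_x=\{(m,\xi)\ |\ m\in\Pi_x,\ \ \xi|_{\Pi_x}=B_z(m,\cdot)\}.$$
By Remark \ref{permutations} and the identity $\sigma z=\mu_\sigma z+P_\sigma$, we have $g_\sigma\Lambda_x=\Lambda_{\sigma x}$ for $\sigma\in S_5$.

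\begin{Lemma}\label{splitting}
There is an orthogonal decomposition $V_\C=U_1\oplus\dots\oplus U_5$ into symplectic planes, one of which is $U_\C$, with the following properties.
\begin{itemize}
\item[-] The five conic fibrations of $S$ can be written $\pi_i:S\to\P(U_i)$ in such a way that $\Lambda=\bigoplus\ell_i$, where $\ell_i=\pi_i^*\OO(-1)\subset U_i\otimes\OO_S$.
\item[-] The group $S_5$ permutes the planes $U_i$ as it permutes the fibrations.
\end{itemize}
Consequently $\Gamma_0\cong(\Z/2\Z)^4\rtimes S_5$ has order $1920$. Its normal subgroup $(\Z/2\Z)^4$ consists of the sign changes on the $U_i$, and these preserve $\Lambda$.
\end{Lemma}
\begin{proof}
Let $x\in S\setminus E$, and let $X=(X_1,X_2,X_3)$ be evaluated at $x$. The first component of $u(X)$ is $b(x,x)\in\Pi_x$. Moreover
$$B_z\big(b(x,x),b(x,y)\big)=X_1B_{Y_2}(x,y)=X_1s_2(x,y).$$
Hence $u(X)\in\Lambda_x$. The map $x\mapsto[u(X)]\in\P(U)$ is the fibration by conics through $p_1,\dots,p_4$. Applying elements of $S_5$, we obtain for each of the five fibrations a symplectic plane $U_i$ and an inclusion $\ell_i\subset\Lambda$.

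For $i\neq j$ the fibers of $\ell_i$ and $\ell_j$ are orthogonal, and $(\pi_i,\pi_j):S\to\P(U_i)\times\P(U_j)$ is dominant. Thus $U_i\perp U_j$. It follows that $V_\C=\bigoplus U_i$, and then that $\Lambda=\bigoplus\ell_i$.

The $\ell_i$ are pairwise non-isomorphic and have the same anticanonical degree. Hence
\begin{equation}\label{nohom}
\Hom(\ell_i,\ell_j)=0\quad\text{for } i\neq j.
\end{equation}
So the decomposition of $\Lambda$ is unique, and $S_5$ permutes the $\ell_i$ and the $U_i$ as claimed. Finally, $\rho$ is the sign change on one of the planes, and its $S_5$-conjugates generate all sign changes.
\end{proof}

\begin{Proposition}\label{R6}
We have $\C(\cQ)^{\Gamma_0}=\C(\cR_6)$.
\end{Proposition}
\begin{proof}
Let $Q$ be general, and consider the sheaf
$$\theta_Q=(V\otimes\OO_S)/(\Lambda+L_Q\otimes\OO_S).$$
Identify $V/L_Q$ with $M^*$ by $(m,\xi)\mapsto\xi-B_Q(m,\cdot)$. Dividing first by the annihilator $\Pi^\perp\subset\Lambda$ of $\Pi$, we see that $\theta_Q$ is the cokernel of $B_{z-Q}:\Pi\to\Pi^*$. It is therefore the line bundle $\cK^{-1}$ on $C_Q$. The cover $\widetilde{C}_Q\to C_Q$ is the one attached to the two-torsion line bundle
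$$\det(\Pi|_{C_Q}/\cK)=\theta_Q\otimes\OO_S(K_S).$$
So giving the sheaf $\theta_Q$ up to isomorphism is the same as giving the curve $C_Q\subset S$ together with its double cover.

The sign changes preserve $\Lambda$, and hence the isomorphism class of $\theta_Q$. Together with Remark \ref{permutations}, this shows that the map $\cQ_\C\dashrightarrow\cR_6$ is $\Gamma_0$-invariant.

Conversely, let $Q$ and $Q'$ lie in a general fiber of this map. The embedding of a general curve of genus six in $S$ is unique up to $S_5$. After applying an element of $S_5$, we may therefore assume that $\theta_Q\cong\theta_{Q'}$. Put
$$\cE=(V\otimes\OO_S)/\Lambda\cong\bigoplus\ell_i^{-1},$$
so that $H^0(S,\cE)=V_\C$. We have the resolution
$$0\to L_Q\otimes\OO_S\to\cE\to\theta_Q\to0,$$
and likewise for $Q'$. Since $H^0(S,\ell_i)=H^1(S,\ell_i)=0$, an isomorphism $\theta_Q\cong\theta_{Q'}$ and its inverse lift uniquely to $\cE$. We obtain an automorphism $d$ of $\cE$, which by (\ref{nohom}) is a scalar on each summand. On global sections, $d$ is a scalar on each $U_i$, and $dL_Q=L_{Q'}$.

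As $L_{Q'}$ is Lagrangian, for $v,v'\in L_Q$ we have $\omega(d^2v,v')=\omega(dv,dv')=0$. Hence $d^2L_Q=L_Q$. If $d^2$ were not a scalar, some polynomial in $d^2$ would be a sign change other than $\pm1$, and it would fix $L_Q$. This does not happen for a general Lagrangian. So $d$ is a sign change up to a scalar, and the general fiber is a single $\Gamma_0$-orbit.
\end{proof}

\begin{Proposition}\label{galois}
The group $\Gamma$ is isomorphic to $W$, and $\Q(\cQ)^\Gamma=\Q(\A_5)$.
\end{Proposition}
\begin{proof}
Let $Q\in\cQ(\C)$ be general and let $\sigma\in S_6$. The threefolds $T_Q$ and $T_{\sigma*Q}$ are birational by Remark \ref{permutations}. By Theorem \ref{dominant} their Prym varieties are general in $\A_{5,\C}$, so they are indecomposable and are not Jacobians. By Theorem \ref{jacobian} they are isomorphic. With Proposition \ref{R6}, this shows that $\Gamma$ fixes $\C(\A_5)$. In particular $\Gamma$ is finite, and
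$$\C(\A_5)\subset\C(\cQ)^\Gamma\subset\C(\cR_6).$$

The $3$-cycle $(123)$ does not act on $M$ as a scalar, so $S_6$ embeds in $\Gamma$. Since $720$ does not divide $1920$, we have $\Gamma\neq\Gamma_0$, and the second inclusion is strict. The monodromy in Theorem \ref{donagi} is primitive, so the first inclusion is an equality.

Thus $\Gamma$ has order $27\cdot1920=51840$. It surjects onto the Galois group $W$ of the Galois closure of $\C(\cR_6)/\C(\A_5)$, and so $\Gamma\cong W$. Both the action and the map to $\A_5$ are defined over $\Q$, so the equality of fields descends to $\Q$.
\end{proof}

From now on we identify $\Gamma$ with $W$.

\section{Moduli of abelian fivefolds in characteristic two: birational geometry}\label{birational}
\subsection{The spinor tenfold}
Since $-1$ acts trivially on $\overline{V}=V/2V$, the group $W$ acts linearly on this space. Consider on $\overline{V}$ the split quadratic form
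$$\fq(m,\xi)=\xi(m),$$
whose polar form is the reduction of $\omega$. The variety of five-dimensional totally singular subspaces for $\fq$ has two connected components, each smooth of dimension ten. Let $\Sigma\subset\LG_{\F_2}$ be the one containing $\overline{M}$.

\begin{Lemma}\label{spinor}
The group $W$ preserves $\fq$ and $\Sigma$, and it acts faithfully on $\Sigma$.
\end{Lemma}
\begin{proof}
The map $g_\sigma$ preserves $\fq$ by (\ref{gsigma}), because $B_{P_\sigma}(m,m)$ is even for all $m\in M$. It stabilizes the maximal totally singular subspace $\overline{M}{}^*$, and hence each of the two components.

We have $\fq(u(X))=2X_1X_2=0$, so the image $\overline{U}$ of $U$ is totally singular. By (\ref{rho}),
$$\fq(\rho v)=\fq(v)+\omega(v,u_2)\,\omega(v,u_1)+\omega(v,u_1)\,\omega(v,u_2)=\fq(v).$$
A maximal totally singular subspace containing $\overline{U}$ is orthogonal to $u_1$ and $u_2$, so $\rho$ fixes it. Thus $\rho$ also preserves each component.

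The graphs of the alternating forms on $\overline{M}$ form an open subset $\wedge^2\overline{M}{}^*$ of $\Sigma$. The $3$-cycle $(123)$ acts on it by an affine map whose linear part permutes the three distinct elements $a_i\wedge a_i'$ cyclically. So an element of order three acts non-trivially on $\Sigma$. Every non-trivial normal subgroup of $W$ contains all the elements of odd order, and hence the action is faithful.
\end{proof}

The scheme $\LG$ is regular of dimension $16$, and $\Sigma$ is a regular closed subscheme of codimension six. Let $\cN$ be its normal bundle. It is a $W$-linearized vector bundle of rank six on $\Sigma$.

\begin{Theorem}\label{model}
The moduli space $\A_{5,\F_2}$ is birational to $\P(\cN)/W$.
\end{Theorem}
\begin{proof}
Blow up $\LG$ along $\Sigma$. The group $W$ acts on the blow-up and preserves the exceptional divisor $\P(\cN)$.

Choose a basis of $M$. The graphs of the symmetric matrices $(b_{ij})$ form an affine open subset of $\LG$, on which the ideal of $\Sigma$ is
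$$(2,b_{11},\dots,b_{55}).$$
The chart of the blow-up on which this ideal is generated by $2$ is the affine space over $\Z$ with coordinates $b_{ii}/2$ and $b_{ij}$, for $i<j$. These are the coefficients of the quadratic form with polar form $(b_{ij})$. So the chart is $\cQ$, mapping to $\LG$ by $Q\mapsto L_Q$, and it meets the exceptional divisor in $\cQ_{\F_2}$.

It follows that the ring $R$ of Theorem \ref{dominant} is the local ring at the generic point of $\P(\cN)$. Hence $W$ preserves $R$, and the residue field $\kappa$ is the function field of $\P(\cN)$. By Lemma \ref{spinor}, $W$ acts faithfully on $\kappa$.

Let $R_0$ be the local ring of $\A_5$ at the generic point of $\A_5\otimes\F_2$. It is a discrete valuation ring, whose residue field we call $\kappa_0$. By Theorem \ref{dominant}, $R$ dominates $R_0$. By Proposition \ref{galois}, $W$ fixes $R_0$ pointwise, so $\kappa_0\subset\kappa^W$. The residue degree of an extension of valuation rings is at most the degree of the extension of fraction fields. Therefore
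$$|W|=[\kappa:\kappa^W]\leq[\kappa:\kappa_0]\leq[\Q(\cQ):\Q(\A_5)]=|W|,$$
and $\kappa_0=\kappa^W$.

Finally, the principally polarized abelian variety $P_\kappa$ gives inclusions $\kappa_0\subset\F_2(\A_{5,\F_2})\subset\kappa$, the first of which is purely inseparable. As $\kappa/\kappa_0$ is Galois, this first inclusion is an equality.
\end{proof}

\subsection{Rationality of the quotient}
We regard $\fh$ as an affine space over $\F_2$. The group $W$ acts faithfully on $\P(\fh)\cong\P^5$, since $GL_6(\F_2)$ contains no non-trivial scalars.

\begin{Theorem}\label{quotient}
Over $\F_2$, the variety $\P(\cN)/W$ is birational to $\fh/W\times\mathbb{A}^9$.
\end{Theorem}
\begin{proof}
Both $\cN$ and $\fh\otimes\OO_\Sigma$ are $W$-linearized bundles of rank six on $\Sigma$. Applying (\ref{noname}) twice, we get
$$\P(\cN)/W\sim\Sigma/W\times\P^5\sim(\Sigma\times\P(\fh))/W.$$

We now project to the second factor. Let $K'=\F_2(\P(\fh))$ and $K=(K')^W$. By Galois descent, $V'=(\overline{V}\otimes K')^W$ is a ten-dimensional vector space over $K$, on which $\fq$ induces a non-degenerate quadratic form. The generic fiber of
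$$(\Sigma\times\P(\fh))/W\to\P(\fh)/W$$
is $\Sigma_{K'}/W$. This is one of the two components of the variety of five-dimensional totally singular subspaces of $V'$.

The set $\Sigma(\F_2)$ has $3\cdot5\cdot9\cdot17$ elements. This number is odd, so a Sylow $2$-subgroup $W_2\subset W$ fixes one of them. By descent, $V'$ acquires a five-dimensional totally singular subspace over $(K')^{W_2}$, which is an extension of $K$ of odd degree. By Springer's theorem the anisotropic part of $V'$ is zero. So $V'$ is split over $K$, and each of the two components contains $\mathbb{A}^{10}_K$ as a dense open subset. Hence
$$(\Sigma\times\P(\fh))/W\sim\P(\fh)/W\times\mathbb{A}^{10}.$$
Finally, (\ref{noname}) applied to the tautological line bundle gives $\P(\fh)/W\times\mathbb{A}^1\sim\fh/W$.
\end{proof}

It remains to see that $\fh/W$ is rational. This is a case of known results on the invariants of finite orthogonal groups in characteristic two \cite{Ra,TW}. We include a short proof.

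\begin{Lemma}\label{orthogonal}
Let $q$ be a quadratic form on $\F_2^6$ with non-degenerate polar form $B$. Then the field $\F_2(x_1,\dots,x_6)^{O(q)}$ is purely transcendental over $\F_2$. In particular, $\fh/W$ is rational over $\F_2$.
\end{Lemma}
\begin{proof}
Let $L=\F_2(x_1,\dots,x_6)$ and $x^{(i)}=(x_1^{2^i},\dots,x_6^{2^i})\in L^6$. Let $K\subset L^{O(q)}$ be the subfield generated by the six elements
$$q(x^{(0)}),\qquad B(x^{(0)},x^{(i)})\quad(i=1,\dots,5).$$
It is enough to prove that $K=L^{O(q)}$.

Any six consecutive vectors $x^{(i)}$ form a basis of $L^6$, since the Moore determinant is non-zero. Let $D$ be the $K$-span of $x^{(0)},\dots,x^{(5)}$, and let $D'$ be the $K$-span of $x^{(1)},\dots,x^{(6)}$. In these bases $q$ has coefficients in $K$, and its coefficients on $D'$ are the squares of those on $D$. Put $\wp(a)=a^2+a$. Since $a^2\equiv a$ modulo $\wp(K)$, the quadratic spaces $D$ and $D'$ have the same Arf invariant in $K/\wp(K)$.

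We claim that $D=D'$. Write the $K$-span of $x^{(1)},\dots,x^{(5)}$ as an orthogonal sum $D_0\oplus Kr$, with $B$ non-degenerate on the four-dimensional space $D_0$. The orthogonal complements of $D_0$ in $D$ and in $D'$ have bases $(r,w)$ and $(r,w')$ with $B(r,w)=B(r,w')=1$. They have the same span over $L$, so $w'=w+cr$ for some $c\in L$. Thus
$$q(w')+q(w)=c+c^2q(r).$$
If $q(r)=0$, this gives $c\in K$. Otherwise, the equality of the Arf invariants gives
$$\wp\big(c\,q(r)\big)=q(r)q(w')+q(r)q(w)\in\wp(K),$$
and again $c\in K$. This proves the claim.

Hence $x^{(6)}=\sum_{i=0}^5c_ix^{(i)}$ with $c_i\in K$, and $c_0\neq0$ because $x^{(1)},\dots,x^{(6)}$ are independent. The polynomial $T^{64}+\sum c_iT^{2^i}\in K[T]$ is separable, and its $64$ roots are the $\F_2$-linear combinations of $x_1,\dots,x_6$. So $L/K$ is Galois, and its group is a subgroup of $GL_6(\F_2)$ fixing the polynomial $q$. This group is therefore $O(q)$.
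\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{structure}]
Theorem \ref{structure} follows from Lemma \ref{spinor}, Theorems \ref{model} and \ref{quotient}, and Lemma \ref{orthogonal}. It gives
$$\A_{5,\F_2}\sim\P(\cN)/W\sim\fh/W\times\mathbb{A}^9\sim\mathbb{A}^{15}$$
over $\F_2$. For any field $k$ of characteristic two we have $\A_{5,k}=\A_{5,\F_2}\otimes k$, so $\A_{5,k}$ is rational over $k$.
\end{proof}

\end{document}
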